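\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\cdim}{\mathcal{C}dim_H}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Conformal loop ensembles and quasisymmetric mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $\kappa\in(8/3,8)$, the carpet or gasket of $\CLE_\kappa$ is almost surely not minimal for conformal dimension. For $\kappa<4$, its conformal dimension is a constant strictly between $1$ and the Hausdorff dimension, and it falls short of $2$ by an amount comparable to $\kappa-8/3$.
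\end{abstract}

\maketitle

\section{Introduction}

How far can a quasisymmetric map lower the dimension of a random fractal? The answer is known for only a few models. Here we take up the question for the conformal loop ensembles $\CLE_\kappa$. Their carpets and gaskets are the proved or conjectured scaling limits of critical clusters in planar percolation, Ising and $O(n)$ models. We ask whether their dimension can be lowered at all, and whether it can be lowered to the topological dimension. To our knowledge, only the trivial bounds were previously available.

\subsection{Conformal dimension}
A homeomorphism $f\colon(X,d_X)\to(Y,d_Y)$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with
\[
\frac{d_Y(f(x),f(y))}{d_Y(f(x),f(z))}\le\eta\left(\frac{d_X(x,y)}{d_X(x,z)}\right)\qquad\text{whenever }x\ne z.
\]
The \emph{conformal dimension} $\cdim X$, introduced by Pansu \cite{Pan}, is the infimum of $\dimh Y$ over all quasisymmetric images $Y$ of $X$. It is monotone under inclusion and lies between the topological and Hausdorff dimensions. We call $X$ \emph{minimal} if $\cdim X=\dimh X$. A general reference is \cite{MT}.

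\subsection{Conformal dimension of carpets and random sets}
The conformal dimension of the standard Sierpi\'nski carpet lies strictly between its topological and Hausdorff dimensions. The carpet contains the product of a Cantor set and an interval, which gives the first inequality \cite{MT}. The second is due to Keith and Laakso \cite{KL}. Mackay \cite{Mac} showed more generally that complete, doubling, annularly linearly connected spaces have conformal dimension above $1$. These arguments need geometric control that is uniform over all locations and scales.

The random theory began with Rossi and Suomala \cite{RS}, who proved that fractal percolation is not minimal. Binder, Hakobyan and Li \cite{BHL} showed that the graph of linear Brownian motion is minimal, and conjectured that $\SLE$ curves are too. Miller and Tian \cite{MTi1,MTi2} proved that for the Brownian sphere and the Brownian tree the conformal dimension equals the topological dimension. Cai, Li and Mesikepp \cite{CLM} initiated the quasisymmetric study of $\CLE_\kappa$. They showed that for $\kappa\le4$ the carpet is homeomorphic to the Sierpi\'nski carpet, but is not quasisymmetric to a round carpet.

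\subsection{Main result}
Let $K$ be the closed set obtained from $\overline\D$ by removing the regions surrounded by the loops of a $\CLE_\kappa$ in the unit disc. It is called the \emph{carpet} if $8/3<\kappa\le4$ and the \emph{gasket} if $4<\kappa<8$. Almost surely,
\begin{equation}\label{eq:dim}
\dimh K=d(\kappa):=2-\alpha(\kappa),\qquad \alpha(\kappa)=\frac{(8-\kappa)(3\kappa-8)}{32\kappa}.
\end{equation}

\begin{theorem}\label{thm:main}
For every $\kappa\in(8/3,8)$, there is $t(\kappa)<d(\kappa)$ such that $\cdim K\le t(\kappa)$ almost surely. If $\kappa\le4$, then $\cdim K$ is almost surely equal to a constant $Q(\kappa)$, and
\[
1<Q(\kappa)<d(\kappa)\qquad\text{for all }\kappa\in(8/3,4).
\]
\end{theorem}

Thus for $\kappa<4$ the $\CLE$ carpet differs both from the Brownian graph and from the Brownian sphere and tree. The deterministic results above do not apply to it, since it has arbitrarily narrow bottlenecks and arbitrarily dense patches.

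We prove the upper bound in Section \ref{sec:upper}, starting from the idea of \cite{RS}. In that paper, a piece of the set is contracted whenever an empty ring surrounds it, and a first moment estimate shows that this happens on enough scales to lower the dimension. Our set is connected, so it has no empty rings. We show that a broken ring suffices. If the holes of $K$ block every ray from a point at some scale, then $K$ can be contracted near that point by a small definite factor. The reason is that chains in $K$ passing through the point must make a detour.

The link between blocked lines and length is familiar from Aizenman and Burchard \cite{AB}, Bishop and Jones \cite{BJ}, and the work of Laakso and of Tyson and Wu on snowflakes \cite{TW}. Building a quasisymmetric metric from weights on chains goes back to Keith and Laakso \cite{KL}, Keith and Kleiner, and Carrasco Piaggio \cite{Car}, and is also used in \cite{MTi1}. We give a short direct construction.

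Section \ref{sec:lower} contains the lower bounds. Theorem \ref{thm:lower} there gives an explicit bound for $Q(\kappa)-1$ and shows that $2-Q(\kappa)$ is comparable to $\kappa-8/3$.

\section{Conformal loop ensembles}\label{sec:cle}

We collect the known facts that we use. Throughout, $B(x,r)$ is a closed disc, $\alpha=\alpha(\kappa)$ and $d=d(\kappa)$. The components of $\overline\D\setminus K$ are called \emph{holes}. The set $K$ is a nowhere dense continuum containing $\partial\D$, and its law is invariant under the M\"obius automorphisms of $\D$ \cite{She,SW,MS}.

A given $z\in\D$ lies almost surely in a hole. Write the conformal radius of this hole at $z$ as $(1-|z|^2)e^{-T}$. Schramm, Sheffield and Wilson \cite{SSW} computed the law of $T$, and in particular showed that
\begin{equation}\label{eq:ssw}
C^{-1}e^{-\alpha t}\le\PP(T>t)\le Ce^{-\alpha t},\qquad t\ge0.
\end{equation}
By Koebe's theorem, it follows that for each $R<1$,
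\begin{equation}\label{eq:onepoint}
\PP(\dist(z,K)\le r)\le C_Rr^\alpha,\qquad |z|\le R,\ r>0.
\end{equation}
The matching lower bound in \eqref{eq:dim} is proved in \cite{NW} for $\kappa\le4$ and in \cite{MSW} for $\kappa>4$.

For $\kappa\le4$, we use the Brownian loop soup \cite{LW}. The soup of intensity $c$ is the Poisson process of loops in $\D$ with intensity measure $c\mu$, where $\mu$ is the conformally invariant Brownian loop measure. We normalise $\mu$ so that the critical intensity is $1$. Sheffield and Werner \cite{SW} proved that for
\[
c=c(\kappa)=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}\in(0,1],
\]
the outer boundaries of the outermost clusters of loops form a $\CLE_\kappa$. These boundaries are disjoint Jordan curves in $\D$, and the holes are their interiors. Adding loops to the soup can only make $K$ smaller. We need three further properties.
\begin{itemize}
\item[(S1)] There is $p_0=p_0(c)>0$ such that each disc $B(y,2r)\subset\D$ contains, with probability $p_0$, a loop of the soup surrounding $B(y,r)$. In that case $B(y,r)\cap K=\varnothing$.
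\item[(S2)] Root each loop at its lexicographically smallest point. The roots of the loops with diameter in $(r/100,r]$ have intensity at most $C_1cr^{-2}$ per unit area, with $C_1$ absolute.
\item[(S3)] Almost surely, every closed disc contained in a hole is separated from infinity by a finite union of loops of the soup.
\end{itemize}
The first two follow from the translation and scale invariance of $\mu$. The third follows from \cite[Theorem 4.1]{BCL}: each cluster has finite subclusters whose filled hulls and outer boundaries converge to those of the cluster in the Hausdorff metric.

For $\kappa>4$, we use the branching $\SLE_\kappa(\kappa-6)$ exploration that defines the ensemble \cite{She,MS}; see also \cite{SSW,MSW}. The branch aimed at $z$ gives decreasing simply connected domains $D_t\ni z$, with conformal radius $(1-|z|^2)e^{-t}$ at $z$, and an angle process $\theta_t$. Let $\FF_t$ be generated by the branch up to time $t$ and by $K\setminus D_t$. Branches evolve independently once their targets are separated, and the construction has the following properties.
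\begin{itemize}
\item[(E1)] The process $\theta$ is a diffusion with respect to $(\FF_t)$. It starts at $0$, reflects at $0$, and on $(0,2\pi)$ it solves
\[
d\theta_t=\sqrt\kappa\,dB_t+\tfrac{\kappa-4}{2}\cot(\theta_t/2)\,dt.
\]
It first hits $2\pi$ at time $T$, and $D_T$ is the hole containing $z$.
\item[(E2)] Let $\tau$ be a stopping time. Given $\FF_\tau$, on the event $\{\tau<T,\ \theta_\tau=0\}$, the set $K\cap D_\tau$ is the conformal image of an independent copy of $K\cap\D$.
\end{itemize}
At a time as in (E2), we may \emph{restart} the exploration. This means that we choose an $\FF_\tau$-measurable conformal map $\psi\colon\D\to D_\tau$ with $\psi(0)=z$, and continue with the $\psi$-image of an independent gasket and its exploration from $1$ to $0$. By M\"obius invariance, restarting preserves the law of $K$ and the properties (E1) and (E2).

\section{Conformal dimension of conformal loop ensembles}\label{sec:upper}

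We begin with the zero-one law for carpets.

\begin{proposition}\label{prop:const}
For $\kappa\in(8/3,4]$, there is a constant $Q(\kappa)$ with $\cdim K=Q(\kappa)$ almost surely. The function $Q$ is non-increasing.
\end{proposition}

\begin{proof}
The compact sets $X\subset\overline\D$ with $\cdim X<s$ form an analytic set. Indeed, they are the projection of the Borel set of pairs $(X,\varrho)$ in which $\varrho\in C(\overline\D\times\overline\D)$ restricts to a quasisymmetrically equivalent metric on $X$ of dimension less than $s$. So $\cdim K$ is measurable in the completed probability space.

Let $\varphi$ be a hyperbolic automorphism of $\D$. It preserves the law of the soup. For $R<1$ and large $k$, the discs $B(0,R)$ and $\varphi^k(B(0,R))$ are disjoint, so the loops contained in them are independent. Hence the action of $\varphi$ on the soup is mixing. Since $\varphi$ is bi-Lipschitz on $\overline\D$, the variable $\cdim K$ is invariant, and therefore almost surely constant. Monotonicity follows by adding loops, since $c(\kappa)$ is increasing.
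\end{proof}

We now construct the metric that lowers the dimension. Let $X\subset\overline\D$ be compact, let $M\ge10$, and put $\ell_n=2M^{-n}$. For $x\in\R^2$ and $n\ge0$, define
\[
b_n(x)=\frac1{\ell_n}\,\min_{|v|=1}\ \max_{0\le t\le\ell_n/3}\dist(x+tv,X).
\]
This number measures how well the complement of $X$ blocks the rays from $x$ at scale $\ell_n$. The function $b_n$ is $\ell_n^{-1}$-Lipschitz, and $0\le b_n\le1/3$ on $X$. For $x\in X$, the disc $B(x,\ell_n)$ is to have new size
\[
h_n(x)=\ell_n\exp\Bigl(\frac{4n}{M}-\frac14\sum_{j=0}^{n-1}b_j(x)^2\Bigr).
\]
For $x,y\in X$ we have
\begin{equation}\label{eq:h}
\frac1{2M}\le\frac{h_{n+1}(x)}{h_n(x)}\le\frac12,\qquad\text{and}\qquad h_n(y)\ge e^{-1/M}h_n(x)\ \text{ if }|x-y|\le2\ell_n.
\end{equation}
The last bound holds because $\frac14\sum_{j<n}|b_j(x)^2-b_j(y)^2|\le\frac13\sum_{j<n}\ell_n/\ell_j\le1/M$.

Let $\mathcal U$ be the class of functions $u\colon X\to\R$ such that, for all $n\ge0$,
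\begin{equation}\label{eq:U}
|u(x)-u(y)|\le h_n(x)+h_n(y)\qquad\text{whenever }|x-y|\le\ell_n.
\end{equation}
Define
\[
\varrho(x,y)=\sup_{u\in\mathcal U}|u(x)-u(y)|.
\]
The upper bound in Theorem \ref{thm:main} is a consequence of the next two lemmas.

\begin{lemma}\label{lem:drop}
Let $X=K$ and let $M$ be large in terms of $\kappa$. Then there is a constant $p<d$ with $\dimh(K,\varrho)\le p$ almost surely.
\end{lemma}

\begin{lemma}\label{lem:qs}
For every compact $X\subset\overline\D$, the function $\varrho$ is a metric and the identity map $(X,|\cdot|)\to(X,\varrho)$ is quasisymmetric.
\end{lemma}

The probabilistic input for Lemma \ref{lem:drop} says that rays stay blocked on many scales even when the point is required to be close to $K$.

\begin{lemma}\label{lem:moment}
Let $X=K$ and let $M$ be large in terms of $\kappa$. For each $R<1$, there is $C=C(\kappa,M,R)$ such that for $|z|\le R$ and $n\ge1$,
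\[
\EE\Bigl[\exp\Bigl(-\frac14\sum_{j<n}b_j(z)^2\Bigr);\ \dist(z,K)\le\ell_n\Bigr]\le C\ell_n^\alpha\exp(-nM^{-3/4}).
\]
\end{lemma}

\begin{proof}[Proof for $\kappa\le4$]
Put $w=M^{-1/4}$, and choose $j_0$ with $\ell_{j_0}<1-R$. Fix a $w$-dense set of at most $7/w$ unit vectors. Let $j\ge j_0$. For each of these vectors $v$, place at least $1/(54w)$ disjoint discs $B(z+tv,4w\ell_j)$ with $t\in[\ell_j/6,\ell_j/3]$. Call $j$ \emph{good} if, for each $v$, one of these discs contains a loop surrounding the concentric disc of half the radius.

If $j$ is good, then each segment of length $\ell_j/3$ from $z$ passes within $w\ell_j$ of the centre of a disc of radius $2w\ell_j$ that misses $K$. Hence $b_j(z)\ge w$. By (S1), for large $M$,
\[
\PP(j\text{ is not good})\le(7/w)(1-p_0)^{1/(54w)}\le M^{-6}.
\]
This event depends only on the loops inside the annulus $\ell_j/10<|x-z|<\ell_j/2$, so the events for different $j$ are independent. The probability that at least half of the levels $j_0\le j<n$ are not good is therefore at most $(2M^{-3})^{n-j_0}\le C\ell_n^2e^{-n}$. Otherwise $\sum_{j<n}b_j(z)^2\ge w^2(n-j_0)/2$. By \eqref{eq:onepoint}, the expectation in the lemma is at most
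\[
C\ell_n^2e^{-n}+C\ell_n^\alpha\exp(-nM^{-1/2}/8),
\]
which suffices for large $M$.
\end{proof}

\begin{proof}[Proof for $\kappa>4$]
The constants $A_i,a_i,p_1,C_0,J,w$ below depend only on $\kappa$.

\emph{Step 1: Blocking one direction.} Explore from $1$ towards $0$, and let $\tau$ be the first zero of $\theta$ after time $1$. With positive probability, $\tau<T$. As $\kappa>4$, the curve has by then cut off an open set from $0$. Since $K$ is nowhere dense, there are a fixed closed disc $B_0\subset\D\setminus\{0\}$, with centre $y_0$, and $A_0<\infty$ such that the event
\begin{equation}\label{eq:trial}
\tau<T,\qquad\tau\le A_0,\qquad B_0\cap(K\cup D_\tau)=\varnothing
\end{equation}
has probability $p_1>0$. This event belongs to $\FF_\tau$. By Koebe's theorems, there is $C_0\ge1$ such that every conformal map $\psi$ on $\D$, with $r=|\psi'(0)|$, satisfies
\[
|\psi(y_0)-\psi(0)|\le C_0r,\qquad \psi(B_0)\supset B(\psi(y_0),r/C_0).
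\]

Now explore towards $z$, and consider a stopping time before $T$ at which $\theta=0$. Given a unit vector $v$, choose the restarting map $\psi$ so that $\psi(y_0)-z$ points in the direction $v$. This can be arranged by precomposing with a rotation, since the image of the circle $\{|y|=|y_0|\}$ surrounds $z$. We call this restart a \emph{trial in direction $v$}. It \emph{succeeds} if \eqref{eq:trial} holds for the new copy, which has conditional probability $p_1$.

A successful trial lasts at most $A_0$ and ends at a zero of $\theta$ before $T$. It also blocks all directions $v'$ with $|v'-v|\le1/(2C_0^2)$: the point $z+|\psi(y_0)-z|v'$ is within $C_0r$ of $z$ and at distance at least $r/(2C_0)$ from $K$. Fix a $1/(2C_0^2)$-dense set of unit vectors $v_1,\dots,v_J$.

\emph{Step 2: Returning to zero.} Write $\PP_\vartheta$ for the law of the diffusion started at $\vartheta\in[0,2\pi)$. Let $\zeta$ be its hitting time of $\{0,2\pi\}$, and put $S(\vartheta)=\PP_\vartheta(\theta_\zeta=0)$. The scale density $\sin(\vartheta/2)^{-2(\kappa-4)/\kappa}$ is integrable, and the speed measure is finite. In natural scale, the Green function of the interval with pole at $\vartheta$ is at most a constant times $S(\vartheta)$. Hence $\EE_\vartheta\zeta\le CS(\vartheta)$, and for a suitable $A_1$ we have $\PP_\vartheta(\zeta>A_1)\le S(\vartheta)/2$. It follows that
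\begin{equation}\label{eq:return}
\PP_\vartheta(\zeta\le A_1,\ \theta_\zeta=0)\ge\tfrac12S(\vartheta),\qquad \PP_\vartheta(T>A_1)\le\tfrac32S(\vartheta).
\end{equation}
A path from $0$ to $2\pi$ visits every intermediate point, so $\PP_\vartheta(T>t)\le\PP_0(T>t)$ for all $\vartheta$ and $t$. The Markov property at time $A_1$, together with \eqref{eq:ssw} and \eqref{eq:return}, now gives
\begin{equation}\label{eq:survive}
\PP_\vartheta(T>t)\le A_2S(\vartheta)e^{-\alpha t},\qquad t\ge A_1.
\end{equation}

\emph{Step 3: Combining the scales.} Put $A_3=A_1+JA_0$, and assume that $\log M>A_3$ and $M>12C_0$. Define $t_j$ by
\[
(1-|z|^2)e^{-t_j}=\ell_j/(3C_0).
\]
Then $t_{j+1}-t_j=\log M$, and $t_j\ge0$ for $j\ge j_0=j_0(M,R)$. From each time $t_j$ with $j\ge j_0$, proceed as follows. If $\theta$ reaches $0$ before $T$ and within time $A_1$, make consecutive trials in the directions $v_1,\dots,v_J$, stopping at the first failure. Let $G_j$ be the event that all $J$ trials take place and succeed.

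We have $G_j\in\FF_{t_{j+1}}$. The conformal radii at which these trials start lie between $e^{-A_3}\ell_j/(3C_0)$ and $\ell_j/(3C_0)$. So Step 1 shows that
\[
b_j(z)\ge w:=e^{-A_3}/(6C_0^2)\qquad\text{on }G_j.
\]
Let $t=t_{n-1}$ and $j_0\le j\le n-2$. On $\{T>t_j\}$, the estimates \eqref{eq:return}, \eqref{eq:ssw} and \eqref{eq:survive} give
\[
\PP(G_j,\ T>t\mid\FF_{t_j})\ge\tfrac12S(\theta_{t_j})\,p_1^J\,\PP_0(T>t-t_j)\ge a_1\PP(T>t\mid\FF_{t_j}),
\]
where $a_1>0$. Put $a_2=1-e^{-w^2/4}$. Conditioning on $\FF_{t_j}$ for $j=n-2,\dots,j_0$ in turn, we obtain
\[
\EE\Bigl[\prod_{j=j_0}^{n-2}(1-a_2\mathbf 1_{G_j});\ T>t\Bigr]\le(1-a_1a_2)^{n-1-j_0}\,\PP(T>t)\le C(1-a_1a_2)^n\ell_n^\alpha.
\]
The product is at least the exponential in the lemma. Moreover, if $\dist(z,K)\le\ell_n$, then $D_T$ has conformal radius at most $4\ell_n<\ell_{n-1}/(3C_0)$, and so $T>t$. Since $a_1a_2$ does not depend on $M$, the lemma follows for large $M$.
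\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:drop}]
Suppose that $x\in K\cap B(z,\ell_n)$. The Lipschitz property of $b_j$ gives $\sum_{j<n}|b_j(x)^2-b_j(z)^2|\le1$. By \eqref{eq:U} at level $n-1$ and \eqref{eq:h},
\begin{equation}\label{eq:diam}
\diam_\varrho(K\cap B(z,\ell_n))\le C\ell_ne^{4n/M}\exp\Bigl(-\frac14\sum_{j<n}b_j(z)^2\Bigr).
\end{equation}
Let $1<p<d$ and $R<1$. Sum over the $O(\ell_n^{-2})$ points $z\in\ell_n\mathbb Z^2\cap B(0,R)$ with $\dist(z,K)\le\ell_n$. By Lemma \ref{lem:moment}, the sum of the $p$-th powers of the right-hand side of \eqref{eq:diam} has expectation at most
\[
C\ell_n^{p-d}\exp\bigl(n(8M^{-1}-M^{-3/4})\bigr).
\]
Take $M$ so large that $8M^{-1}<M^{-3/4}$ and $8M^{-1}<(d-1)\log M$. If $p<d$ is close enough to $d$, independently of $R$, these expectations are summable in $n$. Letting $R\uparrow1$, we conclude that $\dimh(K\cap\D,\varrho)\le p$ almost surely.

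The circle $\partial\D$ is covered by $O(\ell_n^{-1})$ discs of radius $\ell_n$. By \eqref{eq:diam}, the corresponding sum is at most $C\ell_n^{p-1}e^{8n/M}$, which also tends to zero if $p$ is close to $d$.
\end{proof}

For Lemma \ref{lem:qs}, we first isolate the geometric fact that pays for the contraction. An \emph{$\varepsilon$-chain} is a finite sequence in $X$ whose consecutive terms are at distance at most $\varepsilon$.

\begin{proposition}\label{prop:chain}
Let $z_0,\dots,z_k$ be an $\ell_{n+1}$-chain in $B(z_k,2\ell_n)$ with $|z_k-z_0|\ge\ell_n-\ell_{n+1}$. Then
\[
\sum_{i=1}^kh_{n+1}(z_i)\ge h_n(z_k).
\]
\end{proposition}

\begin{proof}
Put $r=|z_k-z_0|$ and $I=[z_0,z_k]$. The polygonal path through the chain has length at most $\Lambda=k\ell_{n+1}$. So it lies in the filled ellipse with foci $z_0,z_k$, major axis $\Lambda$ and semi-minor axis $a=\frac12\sqrt{\Lambda^2-r^2}$. Each point of this ellipse is within $a$ of $I$. Conversely, each perpendicular to $I$ meets the path, so each point of $I$ is within $a+\ell_{n+1}$ of $X$.

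Fix $i$ and put $b=b_n(z_i)$. Choose $z'\in I$ with $|z_i-z'|\le a$. The segment $I$ contains a segment of length $\ell_n/3$ starting at $z'$. Translating this segment to start at $z_i$ shows that $b\ell_n\le2a+\ell_{n+1}$. As $b\le1/3$, this implies $(2a/\ell_n)^2\ge b^2-1/M$. Therefore
\[
\Bigl(\frac kM\Bigr)^2=\frac{r^2+4a^2}{\ell_n^2}\ge1+b^2-\frac3M\ge(1+b^2)\Bigl(1-\frac3M\Bigr)\ge\exp\Bigl(\frac{b^2}2-\frac6M\Bigr).
\]
Combining this with \eqref{eq:h},
\[
h_{n+1}(z_i)=\frac{h_n(z_i)}M\exp\Bigl(\frac4M-\frac{b^2}4\Bigr)\ge\frac{e^{1/M}h_n(z_i)}k\ge\frac{h_n(z_k)}k.
\]
Now sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:qs}]
We will show that for $x,y\in X$,
\begin{equation}\label{eq:twosided}
\frac{h_n(x)}{4M}\le\varrho(x,y)\le3h_n(x)\qquad\text{if }\ell_{n+1}<|x-y|\le\ell_n.
\end{equation}
The upper bound follows from \eqref{eq:U} and \eqref{eq:h}. For the lower bound, we construct members of $\mathcal U$.

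Call $u\colon X\to[0,\infty)$ \emph{$n$-tame} if $u(x)\le u(y)+h_n(x)$ whenever $|x-y|\le\ell_n$. Given an $n$-tame function $u_n$, define
\[
u_{n+1}(x)=\inf\Bigl\{u_n(z_0)+\sum_{i=1}^kh_{n+1}(z_i)\Bigr\},
\]
where the infimum runs over $\ell_{n+1}$-chains $z_0,\dots,z_k=x$ with $k\ge0$. Then $u_{n+1}$ is $(n+1)$-tame. We claim that
\begin{equation}\label{eq:step}
\inf_{X\cap B(x,\ell_n-\ell_{n+1})}u_n\le u_{n+1}(x)\le u_n(x).
\end{equation}
The second inequality is the case $k=0$. For the first, take a chain ending at $x$. Starting from $z_0$, cut it each time it first gets to distance at least $\ell_n-\ell_{n+1}$ from the previous cut point. Each complete piece stays within $\ell_n$ of its starting point. By Proposition \ref{prop:chain} and tameness, its contribution to the sum is at least the increase of $u_n$ between its endpoints. The last cut point lies in $B(x,\ell_n-\ell_{n+1})$, and \eqref{eq:step} follows.

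Fix $x_0\in X$ and $m\ge0$, and put $H=h_m(x_0)/2$. By \eqref{eq:h}, we have $H\le h_m$ on $X\cap B(x_0,\ell_m)$. So the function $u_m$ that vanishes at $x_0$ and equals $H$ elsewhere is $m$-tame. Iterate the construction, and let $u$ be the decreasing limit of the functions $u_n$. The radii in \eqref{eq:step} telescope, so
\[
\inf_{X\cap B(x,\ell_n)}u_n\le u(x)\le u_n(x),\qquad n\ge m.
\]
In particular, $u(x_0)=0$, $0\le u\le H$, and $u=H$ outside $B(x_0,\ell_m)$. By tameness we also have $u_n-h_n\le u\le u_n$ for $n\ge m$.

To check that $u\in\mathcal U$, let $|x-y|\le\ell_n$. If $n\ge m$, then
\[
u(x)-u(y)\le u_n(x)-u_n(y)+h_n(y)\le h_n(x)+h_n(y),
\]
and the same holds with $x$ and $y$ exchanged. If $n<m$ and $u(x)\ne u(y)$, then one of the two points, say $x$, lies in $B(x_0,\ell_m)$. Hence $|u(x)-u(y)|\le H\le h_m(x)\le h_n(x)$. Thus $u\in\mathcal U$. Taking $x_0=x$ and $m=n+1$ proves \eqref{eq:twosided}.

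It follows that $\varrho$ is a metric inducing the Euclidean topology. Let $y,z\ne x$, and let $n,n'$ be the levels of the pairs $(x,y)$ and $(x,z)$ in \eqref{eq:twosided}. With $t=|x-y|/|x-z|$, we have $n'-n<1+\log_Mt$. By \eqref{eq:h},
\[
\frac{\varrho(x,y)}{\varrho(x,z)}\le12M\max\{2^{n'-n},(2M)^{n'-n}\}\le24M^2\max\{t^{\log_M2},t^{\log_M2M}\}.
\]
So the identity map is quasisymmetric.
\end{proof}

\section{Lower bounds for conformal dimension}\label{sec:lower}

The following theorem completes the proof of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:lower}
\emph{(a)} Let $\kappa\in(8/3,4)$, and define $\kappa^*\in(8/3,4)$ by $c(\kappa)+c(\kappa^*)=1$. Then
\[
Q(\kappa)\ge1+\tfrac8{15}\alpha(\kappa^*)>1.
\]
\emph{(b)} There is an absolute constant $C$ such that, for all $\kappa\in(8/3,4]$,
\[
C^{-1}(\kappa-8/3)\le2-Q(\kappa)\le C(\kappa-8/3).
\]
\end{theorem}

Both parts come from random continua that are well spread out. We use a version of the criterion of Pansu and Bourdon \cite{Pan,Bou}; see also \cite[Chapter 4]{MT}. Fix an integer $L\ge2$. Let $\mathcal Q$ be the family of closed $L$-adic squares of side at most $1$, and let $\lambda q$ denote the concentric dilate of $q$ by the factor $\lambda$. For a measure $\nu$ on compact sets $\gamma\subset\R^2$, write
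\[
\nu[q]=\nu\{\gamma:\gamma\cap2q\ne\varnothing\}.
\]

\begin{proposition}\label{prop:crit}
Let $X\subset\R^2$ be a non-degenerate continuum, let $p>1$ and $p'=p/(p-1)$, and let $\delta,A>0$. Suppose that for every open set $O\supset X$ there is a measure $\nu$ of mass at least $\delta$ such that
\begin{itemize}
\item $\nu$-almost every $\gamma$ lies in $O$ and contains a continuum of diameter at least $\delta$;
\item $\sum_{q\in\mathcal Q}\nu[q]^{p'}\le A$.
\end{itemize}
Then $\cdim X\ge p$.
\end{proposition}

\begin{proof}
Suppose that $f$ is quasisymmetric and $\dimh f(X)<p$. Given $\varepsilon>0$, cover $X$ by finitely many non-empty relatively open sets $E_i$ with $\sum_i(\diam f(E_i))^p<\varepsilon$. Their diameters $r_i$ are positive, and uniformly small when $\varepsilon$ is small. Cover each $E_i$ by at most nine squares of $\mathcal Q$ that meet it and have side in $[r_i,Lr_i)$. For such a square $q$, quasisymmetry gives
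\[
\sigma(q):=\diam f(X\cap5q)\le2\eta(15L)\diam f(E_i).
\]
So the resulting family $\mathcal C$ of squares satisfies $\sum_{q\in\mathcal C}\sigma(q)^p\le C\varepsilon$.

Let $O$ be the union of the interiors of the squares $2q$, $q\in\mathcal C$, and let $\nu$ be the corresponding measure. For $\nu$-almost every $\gamma$, there are distinct $q_0,\dots,q_k\in\mathcal C$ such that each $2q_i$ meets $\gamma$, consecutive squares $2q_i$ intersect, and $2q_0$ and $2q_k$ contain two points at distance at least $\delta$. Choose $x_i\in q_i\cap X$. The smaller of $q_{i-1}$ and $q_i$ is contained in the $5$-dilate of the larger. Thus the distance from $f(x_{i-1})$ to $f(x_i)$ is at most $\sigma(q_{i-1})+\sigma(q_i)$.

For small $\varepsilon$ we have $|x_0-x_k|\ge\delta/2$. Hence $\sum_i\sigma(q_i)\ge a$, where $a>0$ depends only on $f$ and $\delta$. Integrating and applying H\"older's inequality,
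\[
a\delta\le\sum_{q\in\mathcal C}\sigma(q)\nu[q]\le(C\varepsilon)^{1/p}A^{1/p'}.
\]
This is false for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}(a)]
We use sprinkling. Let $\mathcal L$ and $\mathcal L^*$ be independent soups of intensities $c(\kappa)$ and $c(\kappa^*)$, with carpets $K$ and $K^*$. Their union has intensity $1$, so its carpet $K'\subset K\cap K^*$ is a $\CLE_4$ carpet. Let $\gamma\subset K'$ be the boundary of the hole of $K'$ containing $0$. Choose $R<1$ and $\delta>0$ so that the event
\[
E=\{\gamma\subset B(0,R),\ \diam\gamma\ge\delta\}
\]
has positive probability. Put $\nu=\PP(\{\gamma\in\cdot\}\cap E\mid\mathcal L)$. This measure is carried by continua in $K$, and it is non-zero with positive probability.

Take $L=2$ and consider the squares of side $r$. Since $\gamma\subset K^*$ and $K^*$ is independent of $\mathcal L$, the estimate \eqref{eq:onepoint} gives the deterministic bound $\nu[q]\le Cr^{\alpha(\kappa^*)}$. Since $\gamma\subset K'$ and $d(4)=15/8$, the same estimate gives $\EE\sum_q\nu[q]\le Cr^{-15/8}$. Summing over all sizes,
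\[
\EE\sum_{q\in\mathcal Q}\nu[q]^{p'}\le C\sum_{r=2^{-n}}r^{(p'-1)\alpha(\kappa^*)-15/8}.
\]
As $p'-1=1/(p-1)$, this is finite for $1<p<1+\frac8{15}\alpha(\kappa^*)$. By Proposition \ref{prop:crit}, $\cdim K\ge p$ with positive probability. Proposition \ref{prop:const} then gives $Q(\kappa)\ge p$.
\end{proof}

For part (b), we bend straight segments around the loops. The grouping of loops below is a multiscale argument in the tradition of \cite{CCD}. Curve families are bent around the holes of deterministic carpets in \cite{MTW}.

\begin{proof}[Proof of Theorem \ref{thm:lower}(b)]
Both $\alpha(\kappa)$ and $c=c(\kappa)$ are comparable to $\kappa-8/3$, and $1\le Q(\kappa)\le2-\alpha(\kappa)$. So it suffices to prove $Q(\kappa)\ge2-Cc$ for small $c$. Put $L=100$ and $s_n=2L^{-n}$. A loop has \emph{level} $n\ge0$ if its diameter is in $(s_{n+1},s_n]$. Fix $N\ge1$, and for now consider only the finitely many loops of level at most $N$.

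\emph{Step 1: Grouping the loops.} Define a \emph{bundle of level $n$ at $y$} recursively. It is either a loop of level $n$ rooted at $y$, or an ordered pair of bundles of level $n+1$ with no loop in common, the first at $y$ and the second within $10s_{n+1}$ of $y$. By induction, all loops of such a bundle lie in $B(y,s_n)$.

The multivariate Mecke formula \cite[Chapter 4]{LP} expresses the expected number of tuples of distinct loops with a given property as an integral against a power of $c\mu$. By (S2) and downward induction, the integral that counts bundles of level $n$ at points of a set $F$ is at most $\lambda_ns_n^{-2}\operatorname{area}(F)$, where
\[
\lambda_{N+1}=0,\qquad\lambda_n=C_1c+100\pi L^2\lambda_{n+1}^2.
\]
For small $c$, this gives $\lambda_n\le2C_1c$ for all $n$ and $N$. By the same formula, these bounds multiply when we count tuples of bundles with no loop in common.

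Let $Y_N$ be the set of loops of level $N$. Given $Y_n$ with $n\ge1$, choose by a fixed rule a maximal family of disjoint pairs of its members at distance at most $10s_n$. These pairs and the loops of level $n-1$ form $Y_{n-1}$. The unpaired members of $Y_n$ are the \emph{obstacles} of level $n$. Obstacles of level $n$ are more than $10s_n$ apart, and distinct obstacles, of any levels, have no loop in common. For small $c$ we have $\PP(Y_0\ne\varnothing)\le1/4$. If $Y_0=\varnothing$, then every loop under consideration belongs to an obstacle.

Let $I_n(x)$ be the indicator that some obstacle of level $n$ is within $4s_n$ of $x$, and put
\[
W_n(x)=\prod_{j=1}^n(1+14I_j(x)).
\]
For every finite set $\mathcal J$ of levels, the product bound gives $\EE\prod_{j\in\mathcal J}I_j(x)\le(32\pi C_1c)^{|\mathcal J|}$. Since $W_n^3\le\prod_{j\le n}(1+15^3I_j)$, expanding the product yields
\begin{equation}\label{eq:W}
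\EE W_n(x)^3\le(1+C_2c)^n,
\end{equation}
with $C_2$ absolute.

\emph{Step 2: The random continuum.} Fix the soup. Let $\gamma_0=\{t\}\times[-2,2]$, with $t$ uniform in $[-1/2,1/2]$. For $n\ge1$, obtain $\gamma_n$ from $\gamma_{n-1}$ as follows. Around each obstacle of level $n$, take an open disc whose radius is uniform in $[2s_n,3s_n]$, independently of all other choices. These discs have disjoint closures. For each disc that meets $\gamma_{n-1}$, delete the disc and add its boundary circle. Each $\gamma_n$ is a continuum containing the endpoints of $\gamma_0$, and $\gamma_n=\gamma_N$ for $n\ge N$.

Every point of $\gamma_n$ is within $6s_n$ of $\gamma_{n-1}$. Hence every point of $\gamma_N$ is within $7s_{n+1}$ of $\gamma_n$. This has two consequences. First, $\gamma_N$ stays at distance more than $s_n$ from the position of each obstacle of level $n$. So if $Y_0=\varnothing$, it misses all loops of level at most $N$. Second, $\gamma_N$ crosses the strip $\R\times[-1/2,1/2]$ inside $\D$. So $\gamma_N\cap\overline\D$ contains a continuum of diameter at least $1$. Let $\nu_N$ be the conditional law of $\gamma_N\cap\overline\D$ given the soup.

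Let $\pi_n(x,r)$ be the conditional probability that $\gamma_n$ meets $B(x,r)$. We claim that
\begin{equation}\label{eq:hit}
\pi_n(x,r)\le2rW_n(x),\qquad 0<r\le s_n.
\end{equation}
This is clear for $n=0$. Suppose that a circle added at step $n$ meets $B(x,r)$. Its centre $y$ is then the unique obstacle of level $n$ within $4s_n$ of $x$. Moreover, $\gamma_{n-1}$ meets $B(x,7s_n)$, and the radius of the circle is within $r$ of $|x-y|$. The last two events are independent, so
\[
\pi_n(x,r)\le\pi_{n-1}(x,r)+I_n(x)\,\pi_{n-1}(x,7s_n)\,\frac{2r}{s_n}.
\]
Since $7s_n\le s_{n-1}$, the claim follows by induction.

\emph{Step 3: Conclusion.} Let $q\in\mathcal Q$ have side $L^{-n}$ and centre $x$. If $\gamma_N$ meets $2q$, then $\gamma_n$ meets $B(x,s_n)$. Thus $\nu_N[q]\le2s_nW_n(x)$ by \eqref{eq:hit}. Take $p'=2+C_2c$, which is at most $3$ for small $c$. By \eqref{eq:W},
\[
\EE\sum_{q\in\mathcal Q}\nu_N[q]^{p'}\le C\sum_{n\ge0}L^{(2-p')n}(1+C_2c)^n<\infty,
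\]
uniformly in $N$. By Markov's inequality, there is $A$ such that for every $N$ the event
\[
Y_0=\varnothing\quad\text{and}\quad\sum_{q\in\mathcal Q}\nu_N[q]^{p'}\le A
\]
has probability at least $1/2$. So with probability at least $1/2$, it occurs for infinitely many $N$.

Fix such a soup satisfying (S3), and let $O\supset K$ be open. The compact set $\overline\D\setminus O$ is covered by finitely many closed discs contained in holes. By (S3), it is separated from infinity by finitely many loops. For large $N$ in our sequence, $\gamma_N$ misses these loops. As $\gamma_N$ is connected and reaches outside $\overline\D$, we get $\gamma_N\cap\overline\D\subset O$. Propositions \ref{prop:crit} and \ref{prop:const} now give
\[
Q(\kappa)\ge\frac{p'}{p'-1}=1+\frac1{1+C_2c}\ge2-C_2c.\qedhere
\]
\end{proof}

\begin{remarks}
\emph{a)} By Theorem \ref{thm:lower}(b), the function $Q$ takes infinitely many values. Moreover, there is an absolute constant $C$ with the following property. If $\kappa_1,\kappa_2\in(8/3,4]$ and $\kappa_2-8/3>C(\kappa_1-8/3)$, then almost surely the $\CLE_{\kappa_1}$ carpet has no quasisymmetric embedding into the $\CLE_{\kappa_2}$ carpet, however the two are coupled.

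\emph{b)} We have not determined the exact value of $Q(\kappa)$. Nor have we decided whether $\cdim K>1$ when $\kappa\ge4$. At $\kappa=4$ the soup is critical, so the proof of Theorem \ref{thm:lower}(a) has no intensity left to add.

\emph{c)} The metric $\varrho$ is abstract, whereas the maps in \cite{RS} extend to the ambient space. We leave open whether a quasiconformal map of the plane can lower the dimension of $K$.
\end{remarks}

\end{document}
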